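\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\dom}{\mathfrak{d}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ib}{\mathfrak{b}}
\newcommand{\im}{\mathfrak{m}}
\newcommand{\ip}{\mathfrak{p}}
\newcommand{\iq}{\mathfrak{q}}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gldim}{gl.dim}

\begin{document}

\title[Global dimension of $C^*$-algebras as rings]{The global dimension of $\C[0,1]$ and of other $C^*$-algebras as abstract rings}
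\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $2^{\aleph_0}=\aleph_n$, where $n$ is finite. We prove
that the abstract ring $\C[0,1]$ has global dimension $n+3$. More
generally, for an infinite-dimensional unital $C^*$-algebra $A$:
\begin{itemize}
\item if $A$ is separable, then its global dimension is $n+3$, unless
the closure of its socle has finite codimension and the dominating
number is less than $2^{\aleph_0}$, in which case it is $n+2$;
\item if $A$ is a von Neumann algebra on a separable Hilbert space,
then its global dimension is $n+2$.
\end{itemize}
When $2^{\aleph_0}>\aleph_\omega$, every infinite-dimensional unital
$C^*$-algebra has infinite global dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital ring. Its \emph{global dimension}, $\gldim A$, is
the supremum of the projective dimensions of the right $A$-modules. We
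consider the problem of computing this number when $A$ is a ring of
continuous functions or a $C^*$-algebra. Modules carry no topology
here, and all exact sequences are allowed. The invariant is therefore
different from the relative dimension of Banach algebras studied in
\cite{helemskii}.

Write $\cont=2^{\aleph_0}=\aleph_n$, and suppose for the moment that
$n$ is finite. Osofsky \cite{osofsky1970}, extending work of Pierce
\cite{pierce}, proved that a countably infinite product of fields,
such as $\C(\N)$, has global dimension $n+1$. Her lower bound comes
from a large supply of idempotents, which $\C[0,1]$ lacks. For general
spaces, it is known that $\C(X)$ is hereditary only when $X$ is finite
(\cite{brookshear}), and that all its ideals are flat exactly when $X$
is an $F$-space (\cite{neville}). Closed one-sided ideals in
$C^*$-algebras are flat by the work of Wodzicki \cite{wodzicki}.
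Together with the estimates of Jensen and Osofsky
(\cite{jensen1966,osofsky1968}), this gives the upper bound $n+3$ for
$C^*$-algebras of cardinality $\cont$. For finite von Neumann algebras,
upper and lower bounds were obtained by Va\v{s} \cite{vas} under the
Continuum Hypothesis. To our knowledge, the exact value has not been
found for any infinite-dimensional separable $C^*$-algebra, even under
that hypothesis.

We shall find it for all of them. Let $A$ be an infinite-dimensional
separable unital $C^*$-algebra, let $J_A$ be the closure of its socle,
and let $\dom$ be the dominating number. Then
(Theorem \ref{separable})
\[
\gldim A=\begin{cases}
n+2&\text{if $A/J_A$ is finite-dimensional and $\dom<\cont$,}\\
n+3&\text{otherwise.}
\end{cases}
\]
In particular $\gldim\C[0,1]=n+3$, and the same holds for
$\C(\mathbb R)$. Thus the Continuum Hypothesis is equivalent to the
equation $\gldim\C[0,1]=4$.

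In \S\ref{vnsection}, we show that every infinite-dimensional unital
$C^*$-algebra has global dimension at least $n+2$, and that this is the
exact value for von Neumann algebras on separable Hilbert spaces and
for the Calkin algebra. If $n$ is infinite, then so are all these
dimensions. No axiom beyond ZFC is used.

The lower bounds rest on an idea of Pham \cite{pham}. He attaches to
each member $E_\alpha$ of Sierpi\'nski's almost disjoint family the set
$N_\alpha$ of those points of a countable sequence space whose
coordinates in $E_\alpha$ are trivial. Any finitely many of these
$\cont$ sets are in general position, and from this he obtains
well-ordered chains of prime ideals of length $\cont$ without any
hypothesis on the continuum. In \S\ref{largesection}, we use these sets
twice: to build a chain of length $\cont$ in a valuation domain, and to
raise a lower bound governed by $\dom$ to one governed by $\cont$.
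Proposition \ref{transfer} then carries the bounds into an arbitrary
$C^*$-algebra by means of states.

Two further ideas are borrowed. Valuation domains given by ultrafilters
were used by Jensen \cite{jensen1982} to study the global dimension of
the ring of entire functions. The way in which zero divisors add one
more dimension goes back to an example of Osofsky \cite{osofsky1969}.

\section{Preliminary definitions and known results}
\label{prelim}

Our reference for homological algebra is \cite{weibel}. Modules are
right modules unless stated otherwise; for a $C^*$-algebra, the
involution shows that the side does not affect the global dimension. By
Auslander's theorem, $\gldim A$ is the supremum of $\pd_A(A/I)$ over the
right ideals $I$ of $A$. We need the following results.

\begin{theorem}[\cite{osofsky1968,osofsky1967}]
\label{osofsky}
Let $m\ge0$ be an integer.
\begin{itemize}
\item[(i)] A direct limit of projective modules over a directed set of
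cardinality at most $\aleph_m$ has projective dimension at most $m+1$.
So does a flat module, if both it and the ring have cardinality at most
$\aleph_m$.
\item[(ii)] If an ideal $\ia$ of a valuation domain $\Oo$ is generated
by $\aleph_m$ elements but by no fewer, then $\pd_\Oo\ia=m+1$, and so
$\pd_\Oo(\Oo/\ia)=m+2$.
\end{itemize}
\end{theorem}

Let $(I_\lambda)$ be an increasing family of right ideals in a ring
$A$, indexed by a directed set, with union $I$. Its \emph{standard
complex} is
\[
D_0=A,\qquad
D_{k+1}=\bigoplus_{\lambda_0\le\cdots\le\lambda_k}I_{\lambda_0}
\quad(k\ge0).
\]
The map $\partial:D_1\to D_0$ is summation, and the other differentials
are the alternating sums of the maps that omit one index. The
subcomplex on the indices $\lambda\le\mu$ is a resolution of $A/I_\mu$,
as one sees by appending $\mu$ to each chain. Passing to the union, $D$
is a resolution of $A/I$. It is a projective resolution if each
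$I_\lambda$ is projective.

Let $P$ be a projective resolution of a module $M$. Then $\pd M\le q$
if and only if $\partial P_{q+1}$ is a direct summand of $P_q$. This
holds if and only if there is a module map
\begin{equation}
\label{split}
\tau:P_q\to P_{q+1}\quad\text{with}\quad
\partial\tau\partial=\partial\ \text{ on }P_{q+1}.
\end{equation}

For an ultrafilter $\U$ on a set $Y$, denote by $\Oo_\U$ the quotient
of $\ell^\infty(Y)$ by the ideal of functions that vanish on a member
of $\U$. We use the same letter for a function and its class. Then
$f\in g\Oo_\U$ if and only if $|f|\le C|g|$ on a member of $\U$ for
some constant $C$, and $\Oo_\U$ is a valuation domain. A Cartesian
power $S$ of a valuation domain is reduced. Each finitely generated
ideal of $S$ is principal, and is isomorphic to $eS$ for an idempotent
$e$; hence it is projective.

The \emph{dominating number} $\dom$ is the least cardinality of a
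subset of $\N^\N$ such that each element of $\N^\N$ is eventually
dominated by a member of that subset. Throughout, $n$ and $d$ are the
ordinals defined by
\[
\cont=\aleph_n,\qquad\dom=\aleph_d,
\]
so that $1\le d\le n$. For a strictly increasing $u\in\N^\N$, set
$\check u(j)=1/k$, where $k$ is least with $j\le u(k)$. Letting $u$ run
through a dominating family, we obtain strictly positive,
non-increasing null sequences
\begin{equation}
\label{scale}
(f_\xi:\ \xi<\dom)
\end{equation}
such that the modulus of every null sequence is eventually dominated by
some $f_\xi$.

Let $A$ be a unital $C^*$-algebra. The closure $J_A$ of its socle is
the closed ideal generated by the projections $p$ with $pAp=\mathbb Cp$.
It is a $c_0$-sum of algebras $\K(H_i)$ of compact operators. If
$A=\C(K)$, then $A/J_A$ is the algebra of continuous functions on the
set of limit points of $K$. Every infinite-dimensional $C^*$-algebra
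contains a self-adjoint element with infinite spectrum
(\cite{ogasawara}).

Let $h\in A$ be self-adjoint, and identify $R=C^*(1,h)$ with
$\C(\sigma(h))$. A state $\omega$ of $A$ \emph{lies over}
$x\in\sigma(h)$ if $\omega(r)=r(x)$ $(r\in R)$. Such a state exists for
every $x$. Consider the seminorm $|a|_\omega=\omega(aa^*)^{1/2}$. By
the Cauchy--Schwarz inequality,
\begin{equation}
\label{states}
\begin{gathered}
\omega(rar')=r(x)\omega(a)r'(x),\qquad |ra|_\omega=|r(x)|\,|a|_\omega,\\
|\omega(ab)|\le|ab|_\omega\le|a|_\omega\|b\|
\end{gathered}
\end{equation}
for all $a,b\in A$ and $r,r'\in R$.

\section{Flat ideals and upper bounds}

The first three lemmas are essentially known (cf.\ \cite{wodzicki}); we
include their short proofs.

\begin{lemma}
\label{radical}
Let $X$ be a topological space, and let $I$ be a radical ideal of
$\C(X)$. Then $I$ is flat, $I^2=I$, and each finite subset of $I$ lies
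in $g\C(X)$ for some $g\in I$ with $g\ge0$.

Moreover, let $\varphi:\C(X)\to B$ be a unital homomorphism into a
reduced commutative ring, or a unital $*$-homomorphism into a
$C^*$-algebra. Then the natural map $I\otimes_{\C(X)}B\to B$ is
injective.
\end{lemma}

\begin{proof}
Given $x_1,\ldots,x_r\in I$, set $g=(\sum|x_i|^2)^{1/4}$. Then $g$ and
$g^{1/2}$ belong to $I$. The functions $b_i=x_i/g$, extended by $0$,
are continuous, and $x_i=gb_i\in I^2$. If $\sum x_ia_i=0$, then
$\sum b_ia_i=0$. So $I$ is flat, by the equational criterion.

It follows that each element of $I\otimes B$ has the form $g\otimes b$
with $g\ge0$. If $\varphi(g)b=0$, then $\varphi(g^{1/2})b=0$ in either
case, and so $g\otimes b=g^{1/2}\otimes\varphi(g^{1/2})b=0$.
\end{proof}

\begin{lemma}
\label{flat}
Let $A$ be a unital $C^*$-algebra. Then every closed submodule of $A^k$
is flat. If $A$ is a von Neumann algebra, then every right ideal of $A$
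is flat.

Consequently, if $|A|=\cont$ and $n$ is finite, then $\gldim A\le n+3$,
and $\gldim A\le n+2$ when $A$ is a von Neumann algebra.
\end{lemma}

\begin{proof}
Let $N\subset A^k$ be a closed submodule. A relation in $N$ has the
form $xa=0$, where $x$ is a matrix with columns in $N$ and $a$ is a
column over $A$. The norm limit
$y=\lim_{\varepsilon\to0+}x(|x|+\varepsilon)^{-1/2}$ exists and has its
columns in $N$. We have $x=y|x|^{1/2}$ and $|x|^{1/2}a=0$. Thus $N$ is
flat.

If $A$ is a von Neumann algebra, the kernel of a module map $A^k\to A$
is $eA^k$ for a projection $e\in M_k(A)$. Hence finitely generated
right ideals are projective, and all right ideals are flat.

Now let $|A|=\cont$, and let $I$ be a right ideal. Map a free module of
rank $\cont$ onto $I$. The kernel is a directed union of closed
submodules of modules $A^k$, and so it is flat. By Theorem
\ref{osofsky}(i), $\pd I\le n+2$. In the von Neumann case, that theorem
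applies to $I$ itself.
\end{proof}

\begin{lemma}
\label{quotient}
Let $J$ be an ideal of a ring $A$ such that $J^2=J$ and $J$ is flat as
a left module. Then $\gldim A/J\le\gldim A$.
\end{lemma}

\begin{proof}
Let $M$ be an $A/J$-module. Then $M\otimes_AJ=M\otimes_AJ^2=0$, and so
$\operatorname{Tor}^A_k(M,A/J)=0$ for $k\ge1$. Thus tensoring with
$A/J$ turns a projective resolution of $M$ over $A$ into one over
$A/J$.
\end{proof}

When the socle is large, the bound $n+3$ can sometimes be improved.

\begin{proposition}
\label{smallupper}
Suppose that $n$ is finite. Let $A$ be a separable unital $C^*$-algebra
such that $A/J_A$ is finite-dimensional. Then
$\gldim A\le\max\set{n+2,d+3}$.
\end{proposition}

\begin{proof}
Set $J=J_A$.

\emph{Claim 1:} $\pd_AJ\le d+1$. Let $\im$ be the ideal of functions in
$\C[0,1]$ that vanish at $0$. With $f_\xi$ as in \eqref{scale}, let
$g_\xi\in\im$ take the value $f_\xi(j)$ at $1/(j+1)$ $(j\in\N)$, be
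affine between consecutive such points, and be constant on $[1/2,1]$.
For each $f\in\im$, there exists $\xi$ such that $|f|\le g_\xi^2$ near
$0$, and then $f\in g_\xi\C[0,1]$. So $\im$ is the union of the free
modules $g_\xi\C[0,1]$, and this union is directed by Lemma
\ref{radical}.

Choose a strictly positive contraction in $J$, and use its functional
calculus to make $A$ a left $\C[0,1]$-module. The map
$\im\otimes_{\C[0,1]}A\to J$ is injective by Lemma \ref{radical}, and
surjective by Cohen's factorization theorem. Thus $J$ is a direct limit
of $\dom$ copies of $A$, and Theorem \ref{osofsky}(i) gives the claim.

\emph{Claim 2:} $IJ$ is flat for each right ideal $I$ of $A$. The
multiplier algebra $W=\prod_i\B(H_i)$ of $J$ is a von Neumann algebra,
and $IJ$ is a right ideal of $W$. By Lemma \ref{flat}, $IJ$ is flat
over $W$, and $J$ is flat as a right $A$-module. Hence $IJ\otimes_WJ$
is flat over $A$. The flatness of $IJ$ over $W$ also shows that
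$IJ\otimes_WJ\cong IJ^2=IJ$. This proves the claim.

By Claim 2 and Theorem \ref{osofsky}(i), $\pd_AIJ\le n+1$. The quotient
$I/IJ$ is a module over the semisimple ring $A/J$, so it is a summand
of a direct sum of copies of $A/J$. By Claim 1, $\pd_A(I/IJ)\le d+2$.
Therefore $\pd_AI\le\max\set{n+1,d+2}$.
\end{proof}

\section{Ideals of large projective dimension in powers of valuation domains}
\label{largesection}

Fix a family $(E_\alpha:\ \alpha<\cont)$ of infinite subsets of $\N$
with finite pairwise intersections. For example, following
Sierpi\'nski, identify $\N$ with the binary tree and take its branches.
Let $\Sigma$ be the countable set of finitely supported sequences of
non-negative integers. Define
\[
w_\alpha(s)=\sum_{k\in E_\alpha}s(k)\quad(s\in\Sigma),\qquad
N_\alpha=\set{s\in\Sigma:\ w_\alpha(s)=0}.
\]
For a finite set $F\subset\cont$, write
$N_F=\bigcap_{\alpha\in F}N_\alpha$, with $N_\emptyset=\Sigma$. The sets
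$N_\alpha$ are adapted from \cite[\S3]{pham}. The next lemma says that
the functions $w_\alpha$ are independent; the existence of independent
families of this size is classical (\cite{engelking}).

\begin{lemma}
\label{position}
For distinct $\alpha_1,\ldots,\alpha_r<\cont$ and integers
$m_1,\ldots,m_r\ge0$, there exists $s\in\Sigma$ with
$w_{\alpha_i}(s)=m_i$ $(1\le i\le r)$.
\end{lemma}

\begin{proof}
Choose $k_i\in E_{\alpha_i}\setminus\bigcup_{j\ne i}E_{\alpha_j}$. Set
$s(k_i)=m_i$, and let $s$ vanish elsewhere.
\end{proof}

Our first application is a version of the increasing chains of
\cite[\S5]{pham}.

\begin{lemma}
\label{longchain}
Let $m\ge0$ be an integer with $\aleph_m\le\cont$. There exist an
ultrafilter $\V$ on $\Sigma$ and a radical ideal $\iq$ of $\Oo_\V$,
generated by elements of $c_0(\Sigma)$, such that
$\pd(\Oo_\V/\iq)=m+2$.
\end{lemma}

\begin{proof}
By Lemma \ref{position}, the sets
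\[
\set{s\in\Sigma:\ w_\alpha(s)+1\ge r(w_\beta(s)+1)}
\qquad(\alpha<\beta<\omega_m,\ r\in\N)
\]
have the finite intersection property. Let $\V$ contain them all. Fix
$\varepsilon\in c_0(\Sigma)$ with values in $(0,1/2]$, and set
$g_\alpha=\varepsilon^{w_\alpha+1}\in c_0(\Sigma)$.

For $\alpha<\beta$ and $r\in\N$, we have
$g_\alpha\le g_\beta^r\le2^{1-r}g_\beta$ on a member of $\V$. Hence the
ideals $g_\alpha\Oo_\V$ $(\alpha<\omega_m)$ increase strictly. Their
union $\iq$ is generated by $\aleph_m$ elements and by no fewer, so
Theorem \ref{osofsky}(ii) applies. If $f^r\in g_\alpha\Oo_\V$, then
$f\in g_{\alpha+1}\Oo_\V$; thus $\iq$ is radical.
\end{proof}

For the rest of this section, we suppose that $n$ is finite. The
following is a form of a theorem of Canjar \cite{canjar}.

\begin{lemma}
\label{canjar}
There exists a free ultrafilter $\U$ on $\N$ such that the image $\ip$
of $c_0$ in $\Oo_\U$ is generated by $\dom$ elements and by no fewer.
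\end{lemma}

\begin{proof}
Let $(f_\xi)$ be as in \eqref{scale}. We choose strictly positive null
sequences $h_\xi$ $(\xi<\dom)$ inductively, so that every finite
intersection of the sets
\[
B_{\eta,\xi}=\set{j\in\N:\ f_\eta(j)\le h_\xi(j)}\qquad(\eta<\xi<\dom)
\]
is infinite.

At stage $\xi$, consider the pairs $(B,f)$, where $B$ is $\N$ or a
finite intersection of sets from earlier stages, and $f$ is the maximum
of finitely many $f_\eta$ with $\eta<\xi$. Let $u_{B,f}(k)$ be the
least $j\in B$ with $j\ge k$ and $f(j)\le1/k$. There are fewer than
$\dom$ pairs. So there is a strictly increasing $u$ such that, for each
pair, $u_{B,f}(k)\le u(k)$ for infinitely many $k$. Set
$h_\xi=\check u$. For each such $k$, the number $j=u_{B,f}(k)\ge k$
lies in $B$ and satisfies $f(j)\le1/k\le h_\xi(j)$. This completes the
stage.

Let $\U$ be a free ultrafilter containing every $B_{\eta,\xi}$. The
$f_\xi$ generate $\ip$. Since $\dom=\aleph_d$ is regular, each subset
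of $\ip$ of cardinality less than $\dom$ is contained in some
$h_\xi\Oo_\U$, and this ideal omits $h_\xi^{1/2}\in\ip$.
\end{proof}

Fix such an ultrafilter, and set $\Oo=\Oo_\U$. Then $\ip$ is the union
of a strictly increasing chain $(p_\xi\Oo:\ \xi<\omega_d)$, and
\begin{equation}
\label{dbound}
\pd_\Oo(\Oo/\ip)=d+2.
\end{equation}
We now use the sets $N_\alpha$ a second time, to pass from $d$ to $n$.
Regard $\Oo$ as the subring of constants in $S=\Oo^\Sigma$. Let
$e_\alpha\in S$ be the characteristic function of
$\Sigma\setminus N_\alpha$. For $\Gamma\subset\cont$, define
\[
\ia_\Gamma=\sum_{\xi<\omega_d}p_\xi S+\sum_{\alpha\in\Gamma}e_\alpha S.
\]
Each countable subset of $\ip$ lies in a single $p_\xi\Oo$. Hence, for
$f\in S$ and finite $F\subset\cont$,
\begin{equation}
\label{membership}
f(s)\in\ip\ \ (s\in N_F)\quad\Longrightarrow\quad f\in\ia_\cont.
\end{equation}
The inductive step in the next proof is modelled on
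\cite{pierce,osofsky1970}.

\begin{proposition}
\label{cbound}
We have $\pd_S(S/\ia_\cont)\ge n+2$.
\end{proposition}

\begin{proof}
For finite $G\subset\cont$, set $e_G=\prod_{\beta\in G}e_\beta$. We
prove by induction on $m$, for $d\le m\le n$, that
\[
\pd_S\bigl(e_G(S/\ia_\Gamma)\bigr)\ge m+2
\quad\text{whenever }|\Gamma|=\aleph_m\text{ and }G\cap\Gamma=\emptyset.
\]
The proposition is the case $\Gamma=\cont$, $G=\emptyset$.

Let $m=d$. By Lemma \ref{position}, some ultrafilter on $\Sigma$
contains $N_\alpha$ $(\alpha\in\Gamma)$ and $\Sigma\setminus N_\beta$
$(\beta\in G)$. The corresponding ultrapower $\Oo'$ of $\Oo$ is a
valuation domain. It is the quotient of $S$ by an ideal generated by
idempotents, so it is flat over $S$. We have
\[
e_G(S/\ia_\Gamma)\otimes_S\Oo'
=\Oo'\Big/\bigcup_{\xi<\omega_d}p_\xi\Oo',
\]
and the ideals $p_\xi\Oo'$ still increase strictly. By Theorem
\ref{osofsky}(ii), this module has projective dimension $d+2$ over
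$\Oo'$. Flat base change does not increase projective dimension, so the
assertion holds for $m=d$.

Now let $m>d$, and suppose that $e_G(S/\ia_\Gamma)$ has projective
dimension at most $m+1$. For $\Delta\subset\Gamma$, consider the
principal ideals $p_\xi S+\sum_{\alpha\in F}e_\alpha S$, indexed by the
pairs $(\xi,F)$ with $\xi<\omega_d$ and $F\subset\Delta$ finite. Let
$P(\Delta)$ be their standard complex, multiplied by $e_G$. It is a
projective resolution of $e_G(S/\ia_\Delta)$ and a subcomplex of
$P(\Gamma)$. Choose $\tau:P_{m+1}(\Gamma)\to P_{m+2}(\Gamma)$ as in
\eqref{split}.

Each summand of $P_{m+1}(\Gamma)$ is cyclic, so $\tau$ maps it into
finitely many summands. If $|\Delta|=\aleph_{m-1}$, then
$P_{m+1}(\Delta)$ has $\aleph_{m-1}$ summands, because $m-1\ge d$.
Enlarging such a set countably many times, we obtain
$\Delta\subset\Gamma$ with
\[
|\Delta|=\aleph_{m-1}\quad\text{and}\quad
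\tau P_{m+1}(\Delta)\subset P_{m+2}(\Delta).
\]
The complex $P(\Gamma)/P(\Delta)$ consists of projective modules and is
zero in degree $0$. Its only homology is $e_G(\ia_\Gamma/\ia_\Delta)$,
in degree $1$. Since $\tau$ passes to this quotient, criterion
\eqref{split} gives
\[
\pd_S\bigl(e_G(\ia_\Gamma/\ia_\Delta)\bigr)\le m.
\]
Take $\beta\in\Gamma\setminus\Delta$. As $e_\beta\ia_\Gamma=e_\beta S$,
the module $e_{G\cup\set{\beta}}(S/\ia_\Delta)$ is a direct summand of
$e_G(\ia_\Gamma/\ia_\Delta)$. But its projective dimension is at least
$m+1$, by the inductive hypothesis. This is a contradiction.
\end{proof}

\section{Global dimension of von Neumann algebras}
\label{vnsection}

We begin with a general construction. Let $A$ be a unital
$C^*$-algebra, let $R$ be a commutative $C^*$-subalgebra containing
$1$, and let $S$ be a Cartesian power of a valuation domain. Let
$\varphi:A\to S$ be an additive map such that
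\begin{equation}
\label{bimodule}
\varphi(1)=1,\qquad\varphi(rar')=\varphi(r)\varphi(a)\varphi(r')
\quad(a\in A,\ r,r'\in R).
\end{equation}
Then $\varphi|_R$ is a ring homomorphism, through which $S$-modules
become $R$-modules. We do not assume that $\varphi$ is multiplicative
on $A$, or that $A$ is flat over $R$.

\begin{definition}
\label{matching}
A right ideal $I$ of $A$ \emph{matches} an ideal $\ia$ of $S$ if:
\begin{itemize}
\item[(a)] for each $a\in I$, there exists $v\in\ia$ with
$\varphi(aA)\subset vS$;
\item[(b)] $I\cap R$ is a radical ideal of $R$, and $\varphi(I\cap R)$
generates $\ia$.
\end{itemize}
\end{definition}

\begin{proposition}
\label{transfer}
Suppose that $I$ matches $\ia$, and that $\pd_S(S/\ia)\ge q$ for some
$q\in\N$.
\begin{itemize}
\item[(i)] We have $\pd_A(A/I)\ge q$.
\item[(ii)] If $t\in R$ satisfies $\varphi(t)=0$ and
$\set{a\in A:\ ta\in I}=I$, then
\[
\pd_A\bigl(A/(I+tA)\bigr)\ge q+1.
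\]
\end{itemize}
\end{proposition}

\begin{proof}
The principal ideals $\ib\subset\ia$ form a directed set. Let $P$ be
their standard complex, which is a projective resolution of $S/\ia$.
Define
\[
I_\ib=\set{a\in I:\ \varphi(aA)\subset\ib}.
\]
These are right ideals of $A$, and their union is $I$ by condition (a).
Let $D$ be their standard complex. It is a resolution of $A/I$, though
not necessarily a projective one. Applying $\varphi$ to each summand
gives an $R$-linear chain map $\Phi:D\to P$.

Set $I_0=I\cap R$. The standard complex $D^R$ of the ideals
$I_\ib\cap R$ of $R$ is a subcomplex of $D$ and a resolution of
$R/I_0$. Take a free resolution $L$ of $R/I_0$ over $R$, and a chain
map $\gamma:L\to D^R\subset D$ that lifts the identity of $R/I_0$.

By Lemma \ref{radical}, $\operatorname{Tor}_k^R(R/I_0,S)=0$ for
$k\ge1$. So, by condition (b), $L\otimes_RS$ is a free resolution of
$S/\ia$. The chain map $L\otimes_RS\to P$ induced by $\Phi\gamma$ lifts
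the identity, and is therefore a homotopy equivalence. Since
$\pd_S(S/\ia)\ge q$, there exist an $S$-module $M$ and a cocycle
$z:P_q\to M$ that is not a coboundary. It follows that
\begin{equation}
\label{nonzero}
z\Phi\gamma:L_q\to M\quad\text{is not a coboundary in }
\operatorname{Hom}_R(L,M).
\end{equation}

(i) Suppose that $A/I$ has a projective resolution $Q$ with $Q_q=0$.
The comparison theorem gives an $R$-linear chain map $L\to Q$ over the
natural map $R/I_0\to A/I$, and an $A$-linear chain map $Q\to D$ over
the identity. Their composite vanishes in degree $q$. It is homotopic
to $\gamma$, because $L$ is free and $D$ is a resolution. This
contradicts \eqref{nonzero}.

(ii) By \eqref{bimodule}, $tI_\ib\subset I_\ib$ for each $\ib$. So left
multiplication by $t$ is an $A$-linear chain map on $D$. Let $D'$ be
its cone:
\[
D'_k=D_k\oplus D_{k-1},\qquad
\partial(x,y)=(\partial x+ty,-\partial y).
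\]
Since $t$ acts injectively on $A/I$, the complex $D'$ is a resolution
of $A/(I+tA)$. Define $L'$ from $L$ by the same formula. Left and right
multiplication by $t$ agree on $D^R$, and so
$\gamma'=\gamma\oplus\gamma$ is an $R$-linear chain map from $L'$ to
$D'$. The $R$-linear map
\[
z':D'_{q+1}\to M,\qquad z'(x,y)=z\Phi(y),
\]
satisfies $z'\partial=0$.

Suppose that $A/(I+tA)$ has a projective resolution $Q$ with
$Q_{q+1}=0$. As in (i), $\gamma'$ is homotopic to a chain map that
factors through $Q$, and so $z'\gamma'$ is a coboundary. That is, there
exist $R$-linear maps $u:L_q\to M$ and $u':L_{q-1}\to M$ such that
\[
z\Phi\gamma(y)=u(\partial x+ty)-u'(\partial y)
\qquad(x\in L_{q+1},\ y\in L_q).
\]
Take $x=0$. Since $u(ty)=u(y)\varphi(t)=0$, we obtain
$z\Phi\gamma=-u'\partial$. This again contradicts \eqref{nonzero}.
\end{proof}

\begin{theorem}
\label{lower}
Let $A$ be an infinite-dimensional unital $C^*$-algebra. If $n$ is
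finite, then $\gldim A\ge n+2$. Otherwise, $\gldim A=\infty$.
\end{theorem}

\begin{proof}
Let $m\ge0$ be an integer with $\aleph_m\le\cont$, and take $\V$ and
$\iq$ from Lemma \ref{longchain}. Choose a self-adjoint $h\in A$ with
infinite spectrum, and set $R=C^*(1,h)$. Index by $\Sigma$ a sequence
of distinct points $x_s\in\sigma(h)$ that converges to a point
different from all of them. Choose a state $\omega_s$ over each $x_s$.
For $a\in A$, define elements of $S=\Oo_\V$ by
\[
\varphi(a)=(\omega_s(a))_{s\in\Sigma},\qquad
v(a)=(|a|_{\omega_s})_{s\in\Sigma}.
\]
Set $I=\set{a\in A:\ v(a)\in\iq}$.

By \eqref{states}, $\varphi$ satisfies \eqref{bimodule}, $I$ is a right
ideal, and $\varphi(aA)\subset v(a)S$. The ideal
$I\cap R=\set{r\in R:\ \varphi(r)\in\iq}$ is radical. Its image
generates $\iq$, because each element of $c_0(\Sigma)$ has the form
$(r(x_s))$ for some $r\in R$, by Tietze's theorem. Thus $I$ matches
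$\iq$, and $\pd_A(A/I)\ge m+2$ by Proposition \ref{transfer}(i).
\end{proof}

\begin{corollary}
\label{vonneumann}
Suppose that $n$ is finite. Let $A$ be a von Neumann algebra on a
separable Hilbert space, or a quotient of one by a closed ideal. If $A$
is infinite-dimensional, then $\gldim A=n+2$.
\end{corollary}

\begin{proof}
Such a von Neumann algebra has cardinality $\cont$. Its closed ideals
are idempotent, and are flat on either side by Lemma \ref{flat}. Apply
Lemmas \ref{flat} and \ref{quotient} and the theorem.
\end{proof}

This applies to $\ell^\infty$, $\ell^\infty/c_0$, $L^\infty[0,1]$,
$\B(\ell^2)$, the Calkin algebra, and the von Neumann algebra of every
countably infinite group.

\section{Global dimension of separable $C^*$-algebras and rings of continuous functions}

When $A$ is separable, every sequence of states has a weak$^*$
convergent subsequence. This will allow us to use part (ii) of
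Proposition \ref{transfer}.

\begin{lemma}
\label{spectrum}
Let $A$ be a unital $C^*$-algebra such that $A/J_A$ is
infinite-dimensional. Then $A$ contains a self-adjoint element whose
spectrum has infinitely many limit points.
\end{lemma}

\begin{proof}
Choose a self-adjoint $k\in A$ whose image in $A/J_A$ has infinite
spectrum $T$; then $T\subset\sigma(k)$. If infinitely many points of
$T$ are limit points of $\sigma(k)$, we are done.

Otherwise, infinitely many points of $T$ are isolated in $\sigma(k)$.
Their spectral projections $q_1,q_2,\ldots$ are mutually orthogonal and
lie outside $J_A$. Each $q_iAq_i$ is infinite-dimensional, since $q_i$
is not a finite sum of minimal projections. Choose $k_i\in q_iAq_i$
with infinite spectrum and $q_i\le k_i\le2q_i$. The spectrum of
$\sum_i3^{-i}k_i$ has a limit point in each of the disjoint intervals
$[3^{-i},2\cdot3^{-i}]$.
\end{proof}

\begin{lemma}
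\label{separablelower}
Suppose that $n$ is finite, and let $A$ be an infinite-dimensional
separable unital $C^*$-algebra. Then $\gldim A\ge d+3$. If $A/J_A$ is
infinite-dimensional, then $\gldim A\ge n+3$.
\end{lemma}

\begin{proof}
We prove the second assertion first. Let $\Oo$, $\ip$, $S=\Oo^\Sigma$
and $\ia_\cont$ be as in \S\ref{largesection}. Take an element $h$ as
in Lemma \ref{spectrum}, and set $R=C^*(1,h)$. There exist pairwise
disjoint open intervals $U_s$ $(s\in\Sigma)$, each containing a limit
point $y_s$ of $\sigma(h)$.

For each $s$, choose a sequence of distinct points of
$(\sigma(h)\cap U_s)\setminus\set{y_s}$ that converges to $y_s$, and
choose a state over each of these points. Pass to a subsequence along
which the states converge weak$^*$, and split it into its odd and even
terms. We obtain states $\omega_{s,j}$ and $\omega'_{s,j}$ $(j\in\N)$,
over distinct points $x_{s,j}$ and $x'_{s,j}$, such that
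\begin{equation}
\label{samelimit}
\lim_j\omega_{s,j}(a)=\lim_j\omega'_{s,j}(a)
\qquad(a\in A,\ s\in\Sigma).
\end{equation}
Let $K_s$ be the compact set that consists of $y_s$ and all the points
$x_{s,j}$ and $x'_{s,j}$. We have the following interpolation property.
\begin{itemize}
\item[($*$)] Given $r_s\in\C(K_s)$ $(s\in\Sigma)$, there exist $r\in R$
and numbers $c_s>0$ such that $r=c_sr_s$ on each $K_s$.
\end{itemize}
Indeed, extend each $r_s$ to a continuous function that vanishes off
$U_s$, and choose the $c_s$ so that $\sum c_sr_s$ converges in norm.
Note that $(c_s)$ is a unit of $S$.

For $a\in A$, define $\varphi(a),v(a)\in S$ by
\[
\varphi(a)(s)=(\omega_{s,j}(a))_{j\in\N},\qquad
v(a)(s)=(|a|_{\omega_{s,j}})_{j\in\N}.
\]
Let $I$ consist of those $a\in A$ for which there is a finite
$F\subset\cont$ with
\[
|a|_{\omega'_{s,j}}=0\qquad(s\in N_F,\ j\in\N).
\]
By \eqref{states}, $\varphi$ satisfies \eqref{bimodule}, $I$ is a right
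ideal, and $\varphi(aA)\subset v(a)S$.

We \emph{claim} that $I$ matches $\ia_\cont$. Let $a\in I$, with $F$ as
above. By \eqref{samelimit}, $v(a)(s)\in\ip$ for each $s\in N_F$. So
$v(a)\in\ia_\cont$ by \eqref{membership}, and condition (a) of
Definition \ref{matching} holds. In particular,
$\varphi(I\cap R)\subset\ia_\cont$.

The ideal $I\cap R$ is a directed union of ideals defined by vanishing
on a set, so it is radical. Given $\alpha<\cont$, apply ($*$) with
$r_s=0$ for $s\in N_\alpha$ and $r_s=1$ otherwise. We obtain
$r\in I\cap R$ such that $\varphi(r)$ is a unit multiple of $e_\alpha$.
Given $\xi<\omega_d$, represent $p_\xi$ by a null sequence, and apply
($*$) with $r_s(x_{s,j})=p_\xi(j)$ and $r_s=0$ on the rest of $K_s$. We
obtain $r\in I\cap R$ such that $\varphi(r)$ is a unit multiple of
$p_\xi$. This proves condition (b), and hence the claim.

By ($*$) once more, there exists $t\in R$ that vanishes at every
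$x_{s,j}$ and at no $x'_{s,j}$. Then $\varphi(t)=0$. Also, by
\eqref{states}, $ta\in I$ if and only if $a\in I$. Propositions
\ref{cbound} and \ref{transfer}(ii) now give
\[
\pd_A\bigl(A/(I+tA)\bigr)\ge n+3.
\]

For the first assertion, take any self-adjoint $h$ with infinite
spectrum, and make the same construction at a single limit point. It
yields states $\omega_j$ and $\omega'_j$, a map $\varphi:A\to\Oo$, an
element $t$, and the right ideal
\[
I=\set{a\in A:\ |a|_{\omega'_j}=0\ \ (j\in\N)}.
\]
The argument above, without the idempotents $e_\alpha$, shows that $I$
matches $\ip$. By \eqref{dbound} and Proposition \ref{transfer}(ii),
$\pd_A(A/(I+tA))\ge d+3$.
\end{proof}

\begin{theorem}
\label{separable}
Let $A$ be an infinite-dimensional separable unital $C^*$-algebra, and
let $\cont=\aleph_n$. If $n$ is infinite, then $\gldim A=\infty$. If
$n$ is finite, then
\[
\gldim A=\begin{cases}
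n+2&\text{if $A/J_A$ is finite-dimensional and $\dom<\cont$,}\\
n+3&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{proof}
The case of infinite $n$ is contained in Theorem \ref{lower}, so let
$n$ be finite. We have $|A|=\cont$. If $A/J_A$ is infinite-dimensional,
then $\gldim A=n+3$ by Lemmas \ref{flat} and \ref{separablelower}.
Otherwise, Proposition \ref{smallupper}, Theorem \ref{lower} and Lemma
\ref{separablelower} give $\gldim A=\max\set{n+2,d+3}$. This equals
$n+2$ if $d<n$, and $n+3$ if $d=n$.
\end{proof}

Thus, for finite $n$, the ring of convergent sequences and the
unitization of $\K(\ell^2)$ have global dimension $n+3$ if
$\dom=\cont$, and $n+2$ if $\dom<\cont$. An infinite-dimensional simple
separable unital $C^*$-algebra has zero socle, so its global dimension
is $n+3$.

\begin{corollary}
\label{functions}
Suppose that $n$ is finite. Let $X$ be a separable metrizable space
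that contains a compact set with infinitely many limit points, for
example $[0,1]$, $\mathbb R$, or any uncountable Polish space. Then the
ring of all continuous complex-valued functions on $X$ has global
dimension $n+3$, and so does the ring of real-valued ones.
\end{corollary}

\begin{proof}
The bounded functions in $\C(X)$ form a $C^*$-algebra of cardinality
$\cont$, and $\C(X)$ is its localization at the functions without
zeros. So $\gldim\C(X)\le n+3$ by Lemma \ref{flat}. Let $K$ be the
given compact set. Restriction maps $\C(X)$ onto $\C(K)$, and its
kernel is a radical ideal. By Lemmas \ref{radical} and \ref{quotient}
and the theorem, $\gldim\C(X)\ge\gldim\C(K)=n+3$. Finally, a real
algebra and its complexification have the same global dimension.
\end{proof}

\begin{corollary}
The following are equivalent:
\begin{itemize}
\item[(a)] the Continuum Hypothesis holds;
\item[(b)] $\gldim\C[0,1]=4$;
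\item[(c)] $\gldim\B(\ell^2)=3$.
\end{itemize}
\end{corollary}

\begin{proof}
Combine Theorem \ref{lower} with Corollaries \ref{vonneumann} and
\ref{functions}.
\end{proof}

\end{document}
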